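\documentclass{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\subjclass[2020]{Primary 37C40; Secondary 37C20, 37C30, 60E15}
\keywords{Linear response, quadratic response, chaotic hypothesis, correlation dimension, prevalence}

\begin{document}

\title[Response without hyperbolicity]{Linear and quadratic response without hyperbolicity: typical systems of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a typical deterministic system responds smoothly to perturbations as soon as its statistical state has large dimension and converges rapidly to equilibrium. No hyperbolicity or dominated splitting is assumed, and critical points and homoclinic tangencies are allowed.

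For almost every family of $C^r$ maps of a compact manifold, correlation dimension larger than $2kr$ and rapid convergence imply response of order $k$ in the sense of Whitney. Under exponential mixing and a bound on short returns, the formal response series of order $k<r$ converge exponentially and give the true derivatives. This proves a version of a conjecture of Ruelle, with a higher threshold for the dimension. We apply the results to chaotically forced systems, including a forced H\'enon map.
\end{abstract}

\maketitle

\textbf{Response formulas are used with success in large chaotic models which are far from hyperbolic, although they are known to fail for simple maps of the interval. A small noise restores them, whatever the map. This paper shows that a typical deterministic system of large dimension supplies such a noise by itself. The small irregularities of its evolution law do not change in time, but an ensemble of trajectories meets so many of them that only their average effect remains. We obtain in this way linear, quadratic and higher order response from two statistical properties: the dimension of the ensemble and the speed at which it reaches equilibrium.}

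\section{Introduction}

\noindent\textbf{Linear Response and the chaotic hypothesis.} Let $f_h$ be a family of maps, let $L_h$ be the push-forward of measures by $f_h$, and let $m$ be an initial distribution such as the volume. Suppose that $L_h^nm$ converges to an equilibrium $\mu_h$. Response theory asks for an expansion
\begin{equation}\label{eq:taylor}
\mu_h=\mu_0+hR+\tfrac12h^2Q+o(h^2).
\end{equation}
Writing $L$, $\dot L$, $\ddot L$ for $L_h$ and its derivatives at $h=0$, a formal computation gives
\begin{equation}\label{eq:RQ}
R=\sum_{j\ge0}L^j\dot L\mu_0,\qquad
Q=\sum_{j\ge0}L^j\ddot L\mu_0+2\sum_{i,j\ge0}L^j\dot LL^i\dot L\mu_0 .
\end{equation}
Tested on an observable $\varphi$, the $j$-th term of $R$ is the average of a derivative of $\varphi\circ f_0^j$. In a chaotic system this derivative is exponentially large, so the series can converge only through strong cancellations. The chaotic hypothesis of Gallavotti and Cohen \cite{GC} proposes that large chaotic systems behave as if they were uniformly hyperbolic, which would provide these cancellations.

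\smallskip
\noindent\textbf{Response for deterministic systems.} For uniformly hyperbolic attractors, \eqref{eq:taylor} and \eqref{eq:RQ} are due to Ruelle \cite{R97,R98}; see also \cite{GL}. Response is also known for some partially hyperbolic systems \cite{D,Z}, for intermittent maps \cite{BT,K} and for skew products with contracting fibres \cite{AB}. All these proofs use the geometry of the expanding and contracting directions. On the other side, linear response can fail for smooth unimodal maps \cite{BBS} and for exponentially mixing partially hyperbolic diffeomorphisms \cite{Z}. We refer to \cite{B} for a survey.

Ruelle proposed that dimension separates the two behaviors. In \cite{R18} he conjectured, on heuristic grounds, that generically the series for $R$ converges even in the presence of tangencies. His conditions are that the SRB measure has no zero exponent, is exponentially mixing in a suitable sense, and has large enough stable dimension (more than $1/2$, or perhaps $3/2$). We know of no earlier theorem which derives response from dimension and mixing without geometric assumptions.

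\smallskip
\noindent\textbf{Noise in place of hyperbolicity.} For random systems the situation is much better \cite{HM,GG}. Our starting point is the paper of Galatolo and Sedro \cite{GS}, who obtain \eqref{eq:taylor} and \eqref{eq:RQ} for an arbitrary non-singular circle map with Gaussian noise. Their argument uses only the regularizing effect of the noise and convergence to equilibrium. It is natural to look for a deterministic source of the same effect. Wormell and Gottwald \cite{WG} argued that large populations of chaotic units can have linear response when their parameters are spread according to a smooth law. Giulietti, Marmi and Tanzi \cite{GMT} showed that a strongly expanding forcing imitates a random one up to a small error.

\smallskip
\noindent\textbf{Large dimension and the present paper.} We start from any family $F(a,\cdot)$ of $C^r$ maps, $r>1$. We make it typical by letting the parameter depend slightly on the state:
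\begin{equation}\label{eq:family}
f_h(x)=F(h+\xi(x),x).
\end{equation}
The function $\xi$ is drawn once from a Gaussian measure on $C^r$, which can be concentrated as close to $0$ as we wish. Each $f_h$ is then a deterministic $C^r$ map. We say that it has dimension at least $D$ if two independent orbits are $\delta$-close at time $n$ with probability $O(\delta^D)$, the constant being allowed to grow polynomially in $n$. This is the correlation dimension of \cite{GP}, taken along the evolution of $m$.

The mechanism is the following. In different cells of size $\delta$ the map has independent irregularities of size about $\delta^r$. Averaging over them has the effect of a noise, and makes the response smooth on the scale $\delta^r$. The ensemble is spread over at least about $\delta^{-D}$ cells, so the averaging changes its statistics by about $\delta^{D/2}$ at most. A function which can be approximated in this way for every $\delta$ has almost $D/2r$ derivatives.

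Typicality with respect to measures on function spaces is the idea of prevalence \cite{HSY}, used for physical measures by Tsujii \cite{Ts}. Comparing a frozen environment with its average through the intersections of two independent paths is a method from random walks in random environment \cite{BS}. We combine it with Talagrand's inequality \cite{Ta}, which allows us to put the assumptions on the one map that was drawn.

\smallskip
\noindent\textbf{Plan of the paper and main results.} For almost every $\xi$ and every $k\ge1$ we prove the following.
\begin{enumerate}
\item At every parameter of dimension $D>2kr$, the averages at time $n$ have a Taylor expansion of order $k$ whose coefficients and remainder grow only polynomially in $n$ (Theorem \ref{thm:finite}, Section \ref{sec:finite}).
\item On any bounded set of such parameters at which convergence to equilibrium is faster than polynomial, $h\mapsto\mu_h$ agrees with a $C^k$ function outside a set of arbitrarily small measure (Theorem \ref{thm:whitney}, Section \ref{sec:equilibrium}).
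\item At every such parameter with exponential mixing and few short returns, the response series of order $k<r$ converges exponentially and gives the $k$-th derivative (Theorem \ref{thm:ruelle}, Section \ref{sec:formulas}).
\end{enumerate}
Section \ref{sec:reg} contains the regularization argument on which these rest, and Section \ref{sec:forced} verifies all the assumptions for a class of forced systems.

For $k=1$ the third statement is a version of Ruelle's conjecture, with no condition on the exponents. It does not reach his numerical thresholds, our dimension is not his stable dimension, and we add the condition on short returns. Our threshold $2r$ tends to $2$ as $r\to1$, but it grows with the smoothness. We do not claim that it is optimal, and we prove nothing about typical $C^\infty$ maps.

\section{Typical families, response in finite time}\label{sec:finite}

Let $M$ be a closed Riemannian manifold of dimension $d$, let $r>1$ be real, and let $F:\R^p\times M\to M$ be of class $C^r$. We fix a Borel probability measure $m$ on $M$ and a $C^r$ observable $\varphi$ with values in the unit ball of a separable Hilbert space $\cH$. The reader may think of $\cH=\R$. Another choice is a multiple of the Dirac mass at $x$, in a Sobolev space of sufficiently negative order. Our statements then concern the measures themselves, and so all smooth observables at once. We write $\langle\psi,\nu\rangle=\int\psi\,d\nu$.

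For $\ell\ge1$ put $\delta_\ell=2^{-\ell}$. Choose a smooth partition of unity $(b_{\ell,k})_k$ with at most $C\delta_\ell^{-d}$ elements and with $\|b_{\ell,k}\|_{C^j}\le C_j\delta_\ell^{-j}$. We require that the supports have diameter at most $\delta_\ell$ and that each point lies in at most $N$ of them, with $N$ independent of $\ell$. Let $g_{\ell,k}$ be independent standard Gaussian vectors in $\R^p$, fix any $\kappa>0$, and set
\begin{equation}\label{eq:xi}
\xi=\sum_{\ell\ge1}w_\ell\sum_kg_{\ell,k}\,b_{\ell,k},\qquad w_\ell=\kappa\,\ell^{-2}\delta_\ell^{\,r}.
\end{equation}
The $\ell$-th term has $C^r$ norm at most $C\kappa\ell^{-2}\max_k|g_{\ell,k}|$, and the maximum has expectation $O(\sqrt\ell)$. Hence $\xi$ is almost surely $C^r$, and $\E\|\xi\|_{C^r}\le C\kappa$.

For $h\in\R^p$ we define $f_h$ by \eqref{eq:family} and we study
\[
c_n(h)=\langle\varphi,L_h^nm\rangle=\int\varphi\circ f_h^n\,dm .
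\]
We shall also perturb the system at isolated times. Given distinct times $t_1,\dots,t_s$ in $\{0,\dots,n-1\}$, the \emph{kicked average} $c_n(h;u_1,\dots,u_s)$ is defined like $c_n(h)$, except that $f_{h+u_b}$ replaces $f_h$ at time $t_b$.

\begin{theorem}[Response in finite time]\label{thm:finite}
For almost every $\xi$ the following holds for every $h_0\in\R^p$. Suppose that $f=f_{h_0}$ satisfies, for some $D>0$ and $A\ge1$:
\begin{itemize}
\item[(H1)] (dimension) For all $n\ge0$ and $\delta>0$,
\[
(m\times m)\{(x,x'):\dist(f^nx,f^nx')\le\delta\}\le A(n+1)^A\delta^D .
\]
\end{itemize}
Let $\alpha\in(0,D/2r)$ be non-integer. Then for each $n\ge1$ there is a polynomial $T_n$ of degree less than $\alpha$, with coefficients bounded by $Cn^C$, such that
\begin{equation}\label{eq:finite}
\|c_n(h_0+v)-T_n(v)\|\le Cn^C|v|^\alpha\qquad(|v|\le1).
\end{equation}
The constant $C$ does not depend on $n$. It depends on $h_0$ only through $D$, $A$ and an upper bound for $|h_0|$. Suppose in addition:
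\begin{itemize}
\item[(H2)] (short returns) For all $0\le i<n$ and $\delta>0$,
\[
m\{x:\dist(f^ix,f^nx)\le\delta\}\le A(n+1)^A\delta^{D/2}.
\]
\end{itemize}
Then the same conclusion holds for the kicked averages $c_n(h_0;v)$, as functions of $v=(u_1,\dots,u_s)$. The constant depends on $s$ but not on the times of the kicks.
\end{theorem}

\begin{remark}
No mixing is assumed here. If $k\le r$ and $2kr<D$, the theorem bounds the $k$-th derivative of $c_n$ at $h_0$ by a power of $n$, whereas the chain rule gives an exponential bound. The order $\alpha$ may also exceed the smoothness $r$ of the maps.
\end{remark}

\begin{remark}
Some genericity is necessary. The product of any family with a hyperbolic toral automorphism satisfies (H1) and (H2), with $D$ the dimension of the torus. Observables of the first factor keep their response, so counterexamples such as those of \cite{Z} persist when $\xi=0$.

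On $M=\T^d$ one can take $F(a,x)=f(x)+a_0X(x)+(a_1,\dots,a_d)$, where $X$ is a given direction of perturbation. Then $\xi$ adds to $f$ a random term whose law does not depend on $f$. This is the usual form of a prevalence statement in $C^r(\T^d,\T^d)$.
\end{remark}

\begin{remark}
Suppose that $m$ has bounded density and that $f$ is a diffeomorphism with a dominated, uniformly expanded subbundle of dimension $D$. Bounded distortion along discs tangent to the unstable cone, as in \cite{PS}, shows that $f^n_*m$ gives mass at most $C\delta^D$ to every ball of radius $\delta$. Thus (H1) holds, whatever the dynamics in the other directions.
\end{remark}

We prove Theorem \ref{thm:finite} in Section \ref{sec:reg}. In the next two sections $\xi$ is any $C^r$ function for which its conclusions hold.

\section{Response of the equilibrium}\label{sec:equilibrium}

Outside the hyperbolic setting, an equilibrium may exist only on a Cantor set of parameters. Smoothness is then understood in the sense of Whitney.

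\begin{theorem}[Linear, quadratic and higher order response]\label{thm:whitney}
Let $\alpha>0$ be non-integer. Let $E$ be the set of parameters $h$ which satisfy {\rm(H1)} for some $D>2r\alpha$ and some $A$, and also:
\begin{itemize}
\item[(H3)] (convergence to equilibrium) There are $c_\infty(h)\in\cH$ and constants $A_j$ such that $\|c_n(h)-c_\infty(h)\|\le A_jn^{-j}$ for all $n,j\ge1$.
\end{itemize}
For every ball $B$ and every $\eps>0$ there are a compact set $K'\subset E\cap B$ with $|(E\cap B)\setminus K'|<\eps$ and a function of class $C^\alpha$ on $\R^p$ which coincides with $c_\infty$ on $K'$. Its Taylor polynomial at each $h_0\in K'$ is $\lim_nT_n$.

If {\rm(H1)} and {\rm(H3)} hold with uniform constants on an open set, with $D>2r\alpha$, then $c_\infty$ is of class $C^\alpha$ on that set.
\end{theorem}

\begin{remark}
In particular there is linear response for $D>2r$ and quadratic response for $D>4r$, at almost every parameter satisfying (H3). Each holds along a set having that parameter as a density point. The constants in (H1) and (H3) may depend on the parameter in an arbitrary way.
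\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:whitney}]
We use the Remez inequality \cite{BG} in the following form. If a polynomial of degree less than $\alpha$ is bounded by $\sigma$ on a subset of $\{|v|\le\rho\}$ of at least half its measure, then its coefficients of degree $i$ are bounded by $C\sigma\rho^{-i}$. For coefficients in $\cH$, apply the scalar statement to scalar products with unit vectors.

The assumptions define Borel sets of parameters. Choose $D>2r\alpha$, then $A$, then $A_1,A_2,\dots$ so that the set $K\subset E\cap B$ where (H1) and (H3) hold with these constants satisfies $|(E\cap B)\setminus K|<\eps/2$. By the theorems of Lebesgue and Egorov, there are $\rho_0\in(0,1)$ and a compact $K'\subset K$ with $|K\setminus K'|<\eps/2$ such that $K$ fills at least half of every ball of radius $\rho\le\rho_0$ centered in $K'$.

Apply Theorem \ref{thm:finite} at $h_0\in K'$ with an exponent $\beta\in(\alpha,D/2r)$ having the same integer part as $\alpha$. If $h_0+v\in K$ and $|v|\le\rho\le\rho_0$, then
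\[
\|T_{n+1}(v)-T_n(v)\|\le Cn^C\rho^\beta+2A_jn^{-j}.
\]
Take $\rho=\rho_0n^{-j/\beta}$. The coefficients of degree $i$ of $T_{n+1}-T_n$ are then bounded by $C_jn^{C-j(1-i/\beta)}$. Since $i<\beta$ and $j$ is arbitrary, $T_n$ converges faster than any power of $n$ to a polynomial $T^{h_0}$. The convergence is uniform in $h_0\in K'$, and the limits have bounded coefficients.

Now use \eqref{eq:finite} with the exponent $\beta$ and with $n=\lceil|v|^{-\gamma}\rceil$, where $0<C\gamma<\beta-\alpha$. Replacing $c_n$ by $c_\infty$ and $T_n$ by $T^{h_0}$ costs less than any power of $|v|$. Hence
\begin{equation}\label{eq:peano}
\|c_\infty(h)-T^{h_0}(h-h_0)\|\le C|h-h_0|^\alpha\qquad(h_0\in K',\ h\in K).
\end{equation}
Let $h_0,h_1\in K'$ be at distance $\rho\le\rho_0$. By \eqref{eq:peano}, the polynomial $T^{h_0}(h-h_0)-T^{h_1}(h-h_1)$ is $O(\rho^\alpha)$ on half of the ball $|h-h_0|\le\rho$. Its derivatives of order $i$ at $h_0$ are therefore $O(\rho^{\alpha-i})$. These are the compatibility conditions of Whitney's theorem \cite[Chapter VI]{St}, whose linear extension operator also applies to functions with values in $\cH$.

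For the last assertion, take for $K$ a closed ball in the open set and for $K'$ a smaller concentric closed ball.
\end{proof}

\section{The response formulas}\label{sec:formulas}

We now identify the derivatives. Fix $h_0$ and write $f=f_{h_0}$, $L=L_{h_0}$. For a direction $e\in\R^p$ and an integer $a\ge1$ define $L^{(a)}$ by duality:
\[
\langle\psi,L^{(a)}\nu\rangle=\Big\langle\frac1{a!}\frac{d^a}{dt^a}\,\psi\circ f_{h_0+te}\Big|_{t=0},\ \nu\Big\rangle .
\]
This loses $a$ derivatives of $\psi$. For a measure $\mu$ and an integer $1\le k<r$, the \emph{response series of order $k$} is
\begin{equation}\label{eq:series}
\Psi_k(e)=\sum_{s=1}^k\ \sum_{\substack{a_1+\dots+a_s=k\\ a_b\ge1}}\ \sum_{j_1,\dots,j_s\ge0}
\big\langle\varphi,\,L^{j_1}L^{(a_1)}\cdots L^{j_s}L^{(a_s)}\mu\big\rangle .
\end{equation}
Each term is the integral of a H\"older function against $\mu$. In the notation of \eqref{eq:RQ}, $\Psi_1=\langle\varphi,R\rangle$ and $2\Psi_2=\langle\varphi,Q\rangle$. For a diffeomorphism, let $X$ be the vector field such that $X\circ f$ is the derivative of $f_h$ in the direction $e$. Then $\Psi_1=\sum_j\int X\cdot\nabla(\varphi\circ f^j)\,d\mu$ is the series of Ruelle's conjecture.

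\begin{theorem}[Convergence of the response series]\label{thm:ruelle}
Let $1\le k<r$. Suppose that $f$ satisfies {\rm(H1)} and {\rm(H2)} with $D>2kr$, and:
\begin{itemize}
\item[(H4)] (exponential mixing) There are $\theta\in(0,1)$, a probability measure $\mu$, a ball $V\subset\R^p$ centered at $0$, and a class $\cN\ni m$ of probability measures preserved by $L_{h_0+u}$ for all $u\in V$, such that
\begin{align}
|\langle\psi,L^jm-\mu\rangle|&\le A\theta^j\|\psi\|_{C^1},\label{eq:mix1}\\
\Big|\int\eta(u)\,\langle\psi,L^jL_{h_0+u}\nu\rangle\,du\Big|&\le A\theta^j\|\psi\|_{C^1}\|\eta\|_{C^1}\label{eq:mix2}
\end{align}
for all $j\ge0$, $\psi\in C^1(M)$, $\nu\in\cN$, and $\eta\in C_c^1(V)$ with $\int\eta=0$.
\end{itemize}
Then the terms of $\Psi_1,\dots,\Psi_k$ decrease exponentially in $j_1+\dots+j_s$. Moreover, let $k<\alpha<\min(k+1,D/2r)$. As $h\to h_0$ in any set on which {\rm(H3)} holds with uniform constants,
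\begin{equation}\label{eq:expansion}
c_\infty(h)=\langle\varphi,\mu\rangle+\sum_{i=1}^k\Psi_i(h-h_0)+O(|h-h_0|^\alpha).
\end{equation}
\end{theorem}

\begin{remark}
The convergence of the series requires assumptions on the unperturbed parameter only. Inequality \eqref{eq:mix2} says that $f$ forgets a kick whose size has a smooth distribution. The next lemma shows that, when the family can move points in every direction, (H4) follows from exponential mixing in the ordinary sense.
\end{remark}

\begin{lemma}\label{lem:classical}
Let $U\subset M$ be open with $f(\overline U)\subset U$, and let $m$ have a density in $C^1_c(U)$. Suppose that $\partial_aF(h_0+\xi(x),x)$ is onto for all $x\in\overline U$, and that
\[
\Big|\int\psi\circ f^j\,\rho\,dx-\langle\psi,\mu\rangle\int\rho\,dx\Big|\le A\theta^j\|\psi\|_{C^1}\|\rho\|_{C^1}
\]
for all $\psi\in C^1(M)$, $\rho\in C_c^1(U)$ and $j\ge0$. Then {\rm(H4)} holds, with other constants.
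\end{lemma}

\begin{proof}
Inequality \eqref{eq:mix1} is immediate. Let $\cN$ consist of all probability measures on $\overline U$, and take $V$ small. The maps $u\mapsto f_{h_0+u}(x)$, $x\in\overline U$, send $V$ into a fixed compact subset of $U$, and they are projections in suitable $C^r$ coordinates, uniformly in $x$. They therefore push $\eta\,du$ forward to a density with zero integral and H\"older norm at most $C\|\eta\|_{C^1}$. The same holds after integrating in $x$ against $\nu$. Mollifying this density at scale $c\theta^{j/2}$, with $c$ small, and applying the assumption gives \eqref{eq:mix2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ruelle}]
By taking scalar products, (H4) extends to functions $\psi$ with values in $\cH$. The numbers $\theta_1,\theta_2,\dots$ below lie in $(0,1)$.

Fix $e$ and a term $\Theta$ of \eqref{eq:series}, and put $J=j_1+\dots+j_s$. For $i\ge0$ let $\Theta_i$ be the same expression with $L^im$ in place of $\mu$, and let $n=i+J+s$. Consider the kicked average
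\[
G(u_1,\dots,u_s)=\big\langle\varphi,\,L^{j_1}L_{h_0+u_1}\cdots L^{j_s}L_{h_0+u_s}L^im\big\rangle .
\]
It is of class $C^k$, so the polynomial given by Theorem \ref{thm:finite} is its Taylor polynomial of degree $k$.

For $1\le a\le k$ choose a smooth function $\eta_a$, supported in $V\cap\{|u|<1/k\}$, such that $\int\eta_aP=\frac1{a!}\partial_e^aP(0)$ for all polynomials $P$ of degree at most $k$. In particular $\int\eta_a=0$. For $0<\eps\le1$, Theorem \ref{thm:finite} gives
\begin{equation}\label{eq:I}
I_\eps:=\int G(\eps u_1,\dots,\eps u_s)\prod_{b=1}^s\eta_{a_b}(u_b)\,du_b=\eps^k\Theta_i+O(n^C\eps^\alpha).
\end{equation}

Next we bound $I_\eps$ by mixing. Fix all the variables except $u_b$. The measure on which the $b$-th kick acts belongs to $\cN$. This kick is followed by $j_b$ unperturbed steps, and the remaining steps turn $\varphi$ into a test function of $C^1$ norm at most $C^{1+j_1+\dots+j_{b-1}}$. Hence \eqref{eq:mix2}, applied to $\eps^{-p}\eta_{a_b}(\cdot/\eps)$, yields
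\[
\|I_\eps\|\le C\eps^{-p-1}\,\theta^{j_b}\,C^{j_1+\dots+j_{b-1}}\qquad(1\le b\le s).
\]
Take the geometric mean of these bounds with weights proportional to $\gamma^b$. For $\gamma$ small, each $j_b$ appears with a negative coefficient in the exponent, so $\|I_\eps\|\le C\eps^{-p-1}\theta_1^J$. Choosing $\eps^{\alpha+p+1}=\theta_1^J$ in \eqref{eq:I} and using $\alpha>k$, we obtain
\begin{equation}\label{eq:Thetai}
\|\Theta_i\|\le Cn^C\theta_2^J .
\end{equation}

On the other hand $\Theta_i-\Theta=\langle\psi,L^im-\mu\rangle$, where $\psi$ is H\"older with exponent $\min(r-k,1)$ and norm at most $C^{J+1}$. By \eqref{eq:mix1} and mollification, $\|\Theta_i-\Theta\|\le C^{J+1}\theta_3^i$. Thus there is an integer $\lambda\ge1$ such that
\begin{equation}\label{eq:Thetadiff}
\|\Theta_i-\Theta\|\le C\theta_4^{\,i}\qquad\text{whenever }i\ge\lambda J .
\end{equation}
Taking $i=\lambda J$ in \eqref{eq:Thetai} and \eqref{eq:Thetadiff} gives $\|\Theta\|\le C\theta_5^J$. This is the first assertion for $\Psi_k$, and the same argument applies to the lower orders.

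By the chain rule, the coefficient of $t^k$ in $c_n(h_0+te)$ is the sum of all the $\Theta_i$ with $i+J+s=n$. Their number is polynomial in $n$. Those with $i\ge\lambda J$ are exponentially close in $n$ to the corresponding $\Theta$, by \eqref{eq:Thetadiff}. The others are exponentially small in $n$ by \eqref{eq:Thetai}, and so is the rest of the series \eqref{eq:series}. Finitely many directions $e$ determine a polynomial of degree $k$. Hence $T_n$ converges exponentially fast to $\langle\varphi,\mu\rangle+\Psi_1+\dots+\Psi_k$.

Finally \eqref{eq:expansion} follows as \eqref{eq:peano} did. We apply \eqref{eq:finite} with an exponent slightly larger than $\alpha$ and with $n=\lceil|h-h_0|^{-\gamma}\rceil$, where $\gamma$ is small.
\end{proof}

\section{Regularization by frozen disorder}\label{sec:reg}

In this section we prove Theorem \ref{thm:finite}. We use the levels of \eqref{eq:xi} one at a time.

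\subsection{Orbits as explorations}

Fix $n,\ell\ge1$ and drop the index $\ell$ from $\delta$, $w$, $b_k$ and $g_k$. Condition on the Gaussian vectors of all the other levels, so that
\[
\xi=\xi'+w\sum_kg_kb_k
\]
with $\xi'$ fixed. The symbols $\P$ and $\E$ now refer to the finite family $g=(g_k)$. Let $I(x)=\{k:x\in\supp b_k\}$. To make one step from $x$ we need only the $g_k$ with $k\in I(x)$. We consider two procedures, each depending on a variable $v$.

\begin{itemize}
\item In the \emph{plain procedure}, $v=h$. We follow the orbit $x_0=x,\dots,x_n$ of $f_h$. At time $t<n$ we read those $g_k$, $k\in I(x_t)$, which have not been read before. The output is $Y=\varphi(x_n)$.
\item In the \emph{stopped procedure}, $h$ and the times of the kicks are fixed, and $v=(u_1,\dots,u_s)$. We follow the kicked orbit in the same way. We stop, without reading, at the first time $t<n$ at which $I(x_t)$ contains an index already read. There are two outputs: $Y^0$ equals $\varphi(x_n)$ if we never stop and $0$ otherwise, and $Y^1$ is the indicator of stopping.
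\end{itemize}

In both cases let $S(x)$ be the set of indices read, so that $1\le|S(x)|\le q:=Nn$. For any of the outputs $Y$ define
\[
y=\int Y\,dm,\qquad \pi_k=m\{x:k\in S(x)\},\qquad \Pi=\Big(\sum_k\pi_k^2\Big)^{1/2}.
\]
We write $y^0,y^1$ for the integrals of $Y^0,Y^1$. All these quantities depend on $g$ and $v$. We also need the averaged collision probability
\[
Z(v)=\E\,(m\times m)\{(x,x'):S(x)\cap S(x')\ne\emptyset\}.
\]
Since $\Pi^2=\iint|S(x)\cap S(x')|\,dm\,dm$, we have
\begin{equation}\label{eq:PiZ}
0<\Pi^2\le q,\qquad Z\le\E\Pi^2\le qZ .
\end{equation}

\subsection{Regularization of the averages}

The first lemma plays the role of the convolution with the noise kernel in \cite{GS}. A change of the parameter is equivalent to a shift of the $g_k$. The shift is cheap because an orbit reads only $q$ of them.

\begin{lemma}\label{lem:smooth}
For both procedures, $\E y$ is a $C^\infty$ function of $v$, and
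\begin{equation}\label{eq:smooth}
\|\partial_v^j\,\E y\|\le C_j(\sqrt n/w)^j\qquad(j\ge0).
\end{equation}
If $|v-v'|\le3w/\sqrt n$ and $0<\eps<1$, then
\begin{equation}\label{eq:harnack}
Z(v)\le C_\eps Z(v')^{1-\eps},\qquad \E y^1(v)\le C_\eps\big(\E y^1(v')\big)^{1-\eps}.
\end{equation}
The constants do not depend on $n$, $\ell$, $\xi'$, $h$ or the times of the kicks.
\end{lemma}

\begin{proof}
Since $\sum_kb_k=1$, for every $u\in\R^p$ we have
\begin{equation}\label{eq:absorb}
u+\xi(x)=\xi'(x)+w\sum_{k\in I(x)}(g_k+u/w)\,b_k(x).
\end{equation}
Fix $x$, and reserve $N$ slots for each time $t<n$. In the plain procedure, record $g_k+h/w$ in a slot of time $t$ for each $k$ read at that time, in a fixed order. In the stopped procedure, record $g_k+u_b/w$ if $t=t_b$, and $g_k$ if $t$ is not the time of a kick. Fill the unused slots with independent standard Gaussian vectors, shifted in the same way.

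Each index read is new, and it is determined by the values recorded earlier. Hence the record $z\in\R^{pq}$ is Gaussian with identity covariance. Its mean is $\Lambda v$, where $\Lambda$ is a linear map of norm at most $\sqrt q/w$. By \eqref{eq:absorb}, the output is a function of $x$ and $z$ which does not depend on $v$. For the stopped procedure this holds because each $g_k$ enters only one step. Integrating in $x$, we get
\begin{equation}\label{eq:gauss}
\E y(v)=\int\widehat Y(z)\,\Gamma(z-\Lambda v)\,dz,
\end{equation}
where $\Gamma$ is the standard Gaussian density and $\|\widehat Y\|\le1$. In any dimension, the $j$-th derivative of $\Gamma$ along unit vectors has $L^1$ norm at most $C_j$. This proves \eqref{eq:smooth}.

The function $Z$ also has the form \eqref{eq:gauss}, with $2q$ slots and $0\le\widehat Y\le1$. Indeed, run the procedure from $x$, and then run it from $x'$ until it is about to read an index of $S(x)$. Return $1$ if this happens and $0$ otherwise. The two runs use no common $g_k$, so the previous argument applies.

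Finally, if $|v-v'|\le3w/\sqrt n$ then $|\Lambda v-\Lambda v'|\le3\sqrt{2N}$. The ratio $\Gamma(z-\Lambda v)/\Gamma(z-\Lambda v')$ then has norm at most $C_\eps$ in $L^{1/\eps}(\Gamma(z-\Lambda v')\,dz)$. H\"older's inequality gives \eqref{eq:harnack}.
\end{proof}

\subsection{The frozen system is close to its average}

We use Talagrand's convex distance inequality \cite[Theorem 4.1.1]{Ta} in the following form. Let $\mathcal E,\mathcal E'$ be Borel events for the independent variables $g_k$. Suppose that for every $g\in\mathcal E$ there is a unit vector $(\sigma_k)$ in $\ell^2$, with $\sigma_k\ge0$, such that $\sum_{k:g_k\ne g_k'}\sigma_k\ge K$ for all $g'\in\mathcal E'$. Then
\begin{equation}\label{eq:tal}
\P(\mathcal E)\,\P(\mathcal E')\le e^{-K^2/4}.
\end{equation}
It is essential for us that $\sigma$ may depend on $g$.

\begin{lemma}\label{lem:conc}
Fix a procedure, an output, $v$ and $K\ge1$. Outside an event of probability at most $6e^{-K^2/4}$,
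\begin{align}
\|y-\E y\|&\le CK^2q\sqrt Z,\label{eq:conc1}\\
Z&\le CK^4q^2\,\Pi^2+2qe^{-K^2/4},\label{eq:conc2}
\end{align}
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
If $g'$ agrees with $g$ on the indices read from $x$ under $g$, then the run from $x$ is the same for both. The other starting points have measure at most
\[
\Delta(g,g')=\sum_{k:\,g_k\ne g'_k}\pi_k(g).
\]
Each of them changes $Y$ by at most $2$, and changes the indicator of $S(x)$ by at most $\sqrt{2q}$ in $\ell^2$. Therefore
\begin{equation}\label{eq:lip}
\|y(g)-y(g')\|\le2\Delta(g,g'),\qquad|\Pi(g)-\Pi(g')|\le\sqrt{2q}\,\Delta(g,g').
\end{equation}
We apply \eqref{eq:tal} with $\sigma_k=\pi_k(g)/\Pi(g)$. The condition to check is $\Delta(g,g')\ge K\Pi(g)$.

Put $H=1+K\sqrt{2q}$. For any $\rho>0$, \eqref{eq:lip} shows that the condition holds for $\mathcal E=\{\Pi\le\rho\}$ and $\mathcal E'=\{\Pi\ge H\rho\}$. Let $\tau>0$ be a median of $\Pi$. Taking $\rho=\tau$ and then $\rho=\tau/H$, we find that
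\begin{equation}\label{eq:median}
\tau/H<\Pi<H\tau
\end{equation}
and that each of these two inequalities fails with probability at most $2e^{-K^2/4}$. By \eqref{eq:PiZ},
\[
Z\le\E\Pi^2\le H^2\tau^2+2qe^{-K^2/4}.
\]
With the first inequality in \eqref{eq:median} this gives \eqref{eq:conc2}.

Let $g^{(k)}$ be obtained from $g$ by resampling $g_k$. The Efron--Stein inequality \cite[Theorem 3.1]{BLM}, summed over an orthonormal basis of $\cH$, and \eqref{eq:lip} give
\[
\E\|y-\E y\|^2\le\frac12\sum_k\E\|y(g)-y(g^{(k)})\|^2\le2\,\E\Pi^2\le2qZ .
\]
So $\mathcal E'=\{\|y-\E y\|\le2\sqrt{qZ}\}$ has probability at least $1/2$. By \eqref{eq:lip}, we can apply \eqref{eq:tal} to this event and to
\[
\mathcal E=\big\{\Pi\le H\tau,\ \|y-\E y\|\ge2\sqrt{qZ}+2KH\tau\big\}.
\]
Thus $\P(\mathcal E)\le2e^{-K^2/4}$. Since $\tau^2\le2\E\Pi^2\le2qZ$, inequality \eqref{eq:conc1} holds whenever \eqref{eq:median} holds and $g\notin\mathcal E$.
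\end{proof}

\subsection{Proof of Theorem \ref{thm:finite}}

\emph{Step 1: the set of full measure.} Let $\mathcal G_{n,\ell}$ be the set of points of the lattice $\exp(-(n+\ell)^{3/2})\,\mathbb Z^p$ of norm at most $n+\ell$. Apply Lemma \ref{lem:conc} with $K=n+\ell$ to every procedure whose parameters $h,u_1,\dots,u_s$ lie in $\mathcal G_{n,\ell}$, for all outputs and all choices of the times. For fixed $s$ there are at most $\exp(C(n+\ell)^{3/2})$ cases. The bound of the lemma does not depend on $\xi'$, so it also holds without conditioning. By the Borel--Cantelli lemma, almost surely and for every $s$, \eqref{eq:conc1} and \eqref{eq:conc2} hold in all these cases once $n+\ell$ is large. Fix such a $\xi$ of class $C^r$. This choice does not involve $h_0$, $D$, $A$ or $\alpha$.

\smallskip
\emph{Step 2: approximation at one scale.} Let $h_0$ satisfy (H1), and put $c(v)=c_n(h_0+v)$. If (H2) holds we also allow $c(v)=c_n(h_0;v)$. We claim that for every small $\eps>0$ and all $n,\ell$ there is a smooth function $\bar c$, obeying the bounds \eqref{eq:smooth}, such that
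\begin{equation}\label{eq:approx}
\|c(v)-\bar c(v)\|\le Cn^C\delta^{D/2-\eps}\qquad(|v|\le w/\sqrt n).
\end{equation}
For finitely many pairs $(n,\ell)$ we can take $\bar c=0$, so let $n+\ell$ be large. Write $a\lesssim b$ for $a\le C(n\ell)^Cb$, and note that $qe^{-K^2/4}\lesssim\delta^D$.

Rounding the parameters to the nearest points of $\mathcal G_{n,\ell}$ moves them by less than $w/\sqrt n$. It moves every orbit of length $n$ by at most $C^n\exp(-(n+\ell)^{3/2})$, which is less than $\min(\delta,\delta^D)$. So it changes $c$, and any function obeying \eqref{eq:smooth}, by $O(\delta^D)$. It is therefore enough to prove \eqref{eq:approx} at rounded parameters.

Let $h_0'$ be the rounding of $h_0$, and put $\nu_t=L_{h_0'}^tm$. Assumption (H1), used at scale $3\delta$, gives for $t<n$
\[
\sum_k\nu_t(\supp b_k)^2\le N(\nu_t\times\nu_t)\{\dist\le\delta\}\lesssim\delta^D .
\]
Consider either procedure at the parameter $h_0'$, with zero kicks. Then $\pi_k\le\sum_{t<n}\nu_t(\supp b_k)$, so $\Pi\lesssim\delta^{D/2}$, and \eqref{eq:conc2} gives $Z\lesssim\delta^D$. By \eqref{eq:harnack}, we get $Z\lesssim\delta^{D-\eps}$ at all values of the variable within distance $3w/\sqrt n$. At the rounded ones, \eqref{eq:conc1} yields
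\begin{equation}\label{eq:close}
\|y-\E y\|\lesssim\delta^{(D-\eps)/2}.
\end{equation}
For the plain procedure $y=c_n(h)$, so the claim holds with $\bar c(v)=\E c_n(h_0+v)$.

For the stopped procedure, the kicked average differs from $y^0$ by at most $y^1$. A stopped orbit contains two points at distance at most $\delta$, so (H2) at scale $3\delta$ gives $y^1(0)\lesssim\delta^{D/2}$. By \eqref{eq:conc1} at $v=0$ we have $\E y^1(0)\lesssim\delta^{D/2}$, and by \eqref{eq:harnack} we have $\E y^1(v)\lesssim\delta^{(D-\eps)/2}$. Then \eqref{eq:close} gives $y^1(v)\lesssim\delta^{(D-\eps)/2}$ at the rounded values. Applying \eqref{eq:close} also to $y^0$ proves the claim with $\bar c=\E y^0$.

\smallskip
\emph{Step 3: summing over the scales.} Choose $\eps$ so that $D/2-\eps>\alpha(r+\eps)$, and an integer $j_0>\max(\alpha,D/2\eps)$. Put $\rho_\ell=w_\ell\delta_\ell^{\,\eps}/\sqrt n$. By \eqref{eq:smooth}, on the ball $|v|\le\rho_\ell$ the function $\bar c$ is within $C\delta_\ell^{\,\eps j_0}$ of its Taylor polynomial of degree $j_0-1$. By \eqref{eq:approx}, $c$ is within $Cn^C\rho_\ell^\alpha$ of this polynomial on the same ball.

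The ratios $\rho_\ell/\rho_{\ell+1}$ are bounded, and for radii larger than $\rho_1$ we can use the zero polynomial. Hence there is $\Omega=Cn^C\ge1$ such that for every $j\ge0$ some polynomial $P_j$ of degree less than $j_0$ satisfies
\[
\|c(v)-P_j(v)\|\le\Omega\,2^{-j\alpha}\qquad(|v|\le2^{-j}).
\]
The coefficients of $P_0$ are $O(\Omega)$, and the coefficients of degree $i$ of $P_{j+1}-P_j$ are $O(\Omega\,2^{-j(\alpha-i)})$. For $i<\alpha$, the coefficients of degree $i$ of $P_j$ therefore converge, with error $O(\Omega\,2^{-j(\alpha-i)})$. For $i>\alpha$ they are $O(\Omega\,2^{j(i-\alpha)})$. Let $T_n$ be the polynomial formed by the limits of degree less than $\alpha$. Its coefficients are $O(\Omega)$, and $\|P_j-T_n\|\le C\Omega\,2^{-j\alpha}$ on the ball $|v|\le2^{-j}$. Choosing $j$ with $2^{-j-1}<|v|\le2^{-j}$ gives \eqref{eq:finite}. \qed

\section{Linear and quadratic response in chaotically forced systems}\label{sec:forced}

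We now verify all the assumptions for a deterministic counterpart of the systems with noise in \cite{GS}. Let $\cA$ be a hyperbolic automorphism of $\T^D$, and let $W$ be a compact convex set with nonempty interior in a Euclidean space. Consider
\[
F(a,\omega,z)=(\cA\omega,\ \Phi(a,\omega,z)),
\]
where $\Phi$ is of class $C^r$ and $\Phi(0,\omega,W)\subset\operatorname{int}W$ for all $\omega$. To be in the setting of Section \ref{sec:finite}, place $W$ in a large torus and cut $\Phi$ off away from $W$. Let $m$ be the normalized volume on $\T^D\times W$. We assume that the fibres are contracted on average:
\begin{equation}\label{eq:average}
\int_{\T^D}\log\lambda(\omega)\,d\omega<0,\qquad\lambda(\omega)=\max_{z\in W}\|\partial_z\Phi(0,\omega,z)\| .
\end{equation}
The fibre maps may fold, and they may expand more strongly than $\cA$. Contraction on average does not by itself imply linear response: see \cite{Z,Fu} for counterexamples in closely related classes.

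\begin{theorem}\label{thm:forced}
There is $\eps_0>0$ such that the following holds for almost every $\xi$ with $\|\xi\|_{C^1}<\eps_0$. For $|h|<\eps_0$, the map $f_h$ has a physical measure $\mu_h$ whose basin has full volume in $\T^D\times W$. The function $h\mapsto\langle\varphi,\mu_h\rangle$ is of class $C^\alpha$ for every $\alpha<D/2r$. At every such $h$, its Taylor terms of order $k<\min(r,D/2r)$ are given by the exponentially convergent series \eqref{eq:series}.
\end{theorem}

\begin{proof}
Choose $\gamma>0$ with $\int\log(\lambda+\gamma)\,d\omega<0$. Take $\eps_0$ so small that, for $\|\xi\|_{C^1}<\eps_0$ and $|h|<2\eps_0$, the fibre map of $f_h$ over $\omega$ preserves $W$ and has Lipschitz constant at most $\lambda(\omega)+\gamma$ there. Let $\cN$ be the class of probability measures on $\T^D\times W$ whose first marginal is Lebesgue measure. It contains $m$ and is preserved by all these maps.

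Looking only at the first coordinate, we obtain (H1). For $i<n$ the integer matrix $\cA^n-\cA^i$ is non-singular, so it preserves Lebesgue measure on $\T^D$. This gives (H2).

Let $\Delta_j(\omega)=\min\big(1,\prod_{t<j}(\lambda(\cA^t\omega)+\gamma)\big)$. Under $\cA$, the set on which the $j$-th Birkhoff average of a continuous function deviates from its mean by a given amount has exponentially small measure \cite{Y}. Hence $\int\Delta_j\,d\omega\le C\theta^j$ for some $\theta<1$. Fix $z_*\in W$, and for $\psi\in C^1(M)$ put $\psi_j(\omega)=\psi(f_h^j(\omega,z_*))$. Then
\begin{equation}\label{eq:sync}
|\psi(f_h^j(\omega,z))-\psi_j(\omega)|\le C\|\psi\|_{C^1}\Delta_j(\omega)\qquad(z\in W),
\end{equation}
and so
\[
\Big|\langle\psi,L_h^j\nu\rangle-\int\psi_j\,d\omega\Big|\le C\theta^j\|\psi\|_{C^1}\qquad(\nu\in\cN).
\]
Taking $\nu=L_h^im$ shows that $L_h^nm$ converges to an invariant measure $\mu_h$ and that \eqref{eq:mix1} holds. Taking for $\nu$ a kicked measure gives \eqref{eq:mix2}. Thus (H1)--(H4) hold with constants independent of $h$, and Theorems \ref{thm:whitney} and \ref{thm:ruelle} apply.

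Finally, by \eqref{eq:sync} and the ergodicity of $\cA$, for almost every $\omega$ and every $z\in W$ the limit points of the Birkhoff averages of $\psi$ lie within $C\theta^j\|\psi\|_{C^1}$ of $\int\psi_j\,d\omega$. Letting $j\to\infty$, and using a countable dense set of functions $\psi$, shows that the basin of $\mu_h$ has full volume.
\end{proof}

\subsection{Application: a forced H\'enon map}

Let
\[
H_a(z_1,z_2)=\big(1-(1.4+a)z_1^2+z_2,\ 0.3z_1\big),
\]
and let $W$ be the convex quadrilateral which $H_0$ maps into its interior \cite{He}. Fix $z_*\in\operatorname{int}W$ and a smooth function $\chi:\T^D\to(0,1]$, and set
\[
\Phi(a,\omega,z)=\chi(\omega)H_a(z)+(1-\chi(\omega))z_* .
\]
Condition \eqref{eq:average} reads $\int\log\chi\,d\omega<-\log\max_W\|DH_0\|$. It can be satisfied with $\chi=1$ outside a ball of arbitrarily small measure. The fibre then follows the H\'enon dynamics for a proportion of time arbitrarily close to one, and $f_h$ is a diffeomorphism of $\T^D\times W$ onto its image when $h$ and $\xi$ are small.

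Take $r=3$. For almost every small $\xi$, Theorem \ref{thm:forced} gives linear response at all small $h$ when $D\ge7$. When $D\ge13$ it gives the full expansion \eqref{eq:taylor}, with $R$ and $Q$ given by the convergent series \eqref{eq:RQ}.

\begin{thebibliography}{99}

\bibitem{AB} J. F. Alves, W. Bahsoun, \emph{Linear response for skew-product maps with contracting fibres}, arXiv:2602.02317 (2026).

\bibitem{B} V. Baladi, \emph{Linear response, or else}, Proceedings of the ICM, Seoul 2014, Vol. III, 525--545.

\bibitem{BBS} V. Baladi, M. Benedicks, D. Schnellmann, \emph{Whitney--H\"older continuity of the SRB measure for transversal families of smooth unimodal maps}, Invent. Math. 201 (2015), 773--844.

\bibitem{BT} V. Baladi, M. Todd, \emph{Linear response for intermittent maps}, Comm. Math. Phys. 347 (2016), 857--874.

\bibitem{BS} E. Bolthausen, A.-S. Sznitman, \emph{On the static and dynamic points of view for certain random walks in random environment}, Methods Appl. Anal. 9 (2002), 345--375.

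\bibitem{BLM} S. Boucheron, G. Lugosi, P. Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.

\bibitem{BG} Yu. A. Brudnyi, M. I. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. 7 (1973), 345--356.

\bibitem{D} D. Dolgopyat, \emph{On differentiability of SRB states for partially hyperbolic systems}, Invent. Math. 155 (2004), 389--449.

\bibitem{Fu} J. Fu, \emph{Linear response for contracting on average iterated function systems}, arXiv:2604.13111 (2026).

\bibitem{GG} S. Galatolo, P. Giulietti, \emph{A linear response for dynamical systems with additive noise}, Nonlinearity 32 (2019), 2269--2301.

\bibitem{GS} S. Galatolo, J. Sedro, \emph{Quadratic response of random and deterministic dynamical systems}, Chaos 30 (2020), 023113.

\bibitem{GC} G. Gallavotti, E. G. D. Cohen, \emph{Dynamical ensembles in stationary states}, J. Stat. Phys. 80 (1995), 931--970.

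\bibitem{GMT} P. Giulietti, S. Marmi, M. Tanzi, \emph{Random-like properties of chaotic forcing}, arXiv:2104.06434 (2021).

\bibitem{GL} S. Gou\"ezel, C. Liverani, \emph{Banach spaces adapted to Anosov systems}, Ergodic Theory Dynam. Systems 26 (2006), 189--217.

\bibitem{GP} P. Grassberger, I. Procaccia, \emph{Characterization of strange attractors}, Phys. Rev. Lett. 50 (1983), 346--349.

\bibitem{HM} M. Hairer, A. J. Majda, \emph{A simple framework to justify linear response theory}, Nonlinearity 23 (2010), 909--922.

\bibitem{He} M. H\'enon, \emph{A two-dimensional mapping with a strange attractor}, Comm. Math. Phys. 50 (1976), 69--77.

\bibitem{HSY} B. R. Hunt, T. Sauer, J. A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992), 217--238.

\bibitem{K} A. Korepanov, \emph{Linear response for intermittent maps with summable and nonsummable decay of correlations}, Nonlinearity 29 (2016), 1735--1754.

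\bibitem{PS} Ya. B. Pesin, Ya. G. Sinai, \emph{Gibbs measures for partially hyperbolic attractors}, Ergodic Theory Dynam. Systems 2 (1982), 417--438.

\bibitem{R97} D. Ruelle, \emph{Differentiation of SRB states}, Comm. Math. Phys. 187 (1997), 227--241.

\bibitem{R98} D. Ruelle, \emph{Nonequilibrium statistical mechanics near equilibrium: computing higher-order terms}, Nonlinearity 11 (1998), 5--18.

\bibitem{R18} D. Ruelle, \emph{Linear response theory for diffeomorphisms with tangencies of stable and unstable manifolds: a contribution to the Gallavotti--Cohen chaotic hypothesis}, Nonlinearity 31 (2018), 5683--5691.

\bibitem{St} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem{Ta} M. Talagrand, \emph{Concentration of measure and isoperimetric inequalities in product spaces}, Publ. Math. IH\'ES 81 (1995), 73--205.

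\bibitem{Ts} M. Tsujii, \emph{Physical measures for partially hyperbolic surface endomorphisms}, Acta Math. 194 (2005), 37--132.

\bibitem{WG} C. L. Wormell, G. A. Gottwald, \emph{On the validity of linear response theory in high-dimensional deterministic dynamical systems}, J. Stat. Phys. 172 (2018), 1479--1498.

\bibitem{Y} L.-S. Young, \emph{Some large deviation results for dynamical systems}, Trans. Amer. Math. Soc. 318 (1990), 525--543.

\bibitem{Z} Z. Zhang, \emph{On the smooth dependence of SRB measures for partially hyperbolic systems}, Comm. Math. Phys. 358 (2018), 45--79.

\end{thebibliography}

\end{document}
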